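\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Ch{\widehat{\mathbb{C}}}
\def\disk{\mathbb{D}}
\def\Hc{\mathcal{H}}
\def\Xc{\mathcal{X}}
\def\Yc{\mathcal{Y}}
\def\Zc{\mathcal{Z}}
\def\ol{\overline}
\def\sm{\setminus}
\def\cp{\operatorname{cap}}
\def\inte{\operatorname{int}}
\def\supp{\operatorname{supp}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}
\title[Wandering boundary components]
{Wandering boundary components\\ of Fatou domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
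Wandering components of polynomial Julia sets are points; this is the
former Branner--Hubbard conjecture. For rational maps, wandering
components can be Jordan curves, but the known examples are buried. We
prove that, for every rational map, a wandering Julia component that
meets the boundary of a Fatou domain is a point. Nothing is assumed
about critical orbits. We also characterize, in terms of external maps,
the non-degenerate boundary components of an attracting or parabolic
basin. The map only has to be holomorphic near the closure of the basin.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the shape of components of disconnected
Julia sets. Let $f$ be a rational map of degree at least two, and let
$J(f)$ be its Julia set. Components of $J(f)$ are called \emph{Julia
components}, and components of its complement are called \emph{Fatou
domains}. By Sullivan's theorem \cite{Sul85}, every Fatou domain is
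eventually periodic. Julia components behave differently. A disconnected
Julia set has uncountably many components, and all but countably many of
them are \emph{wandering}, i.e., have pairwise distinct images
\cite{McM88}.

We begin with polynomials. A disconnected quadratic Julia set is a
Cantor set. In higher degrees, points and non-degenerate continua can
occur together as Julia components. Branner and Hubbard \cite{BH92}
proved that, for cubic polynomials, the non-degenerate ones are
eventually periodic. Their conjecture for arbitrary degrees was settled
by Qiu and Yin and, independently, by Kozlovski and van Strien.

\begin{thm}[\cite{QY09,KvS09}]\label{t:poly}
Every wandering component of the filled Julia set of a polynomial is a
point.
\end{thm}

For rational maps, wandering Julia components need not be points.
McMullen \cite{McM88} showed that the Julia set of $z^2+\lambda/z^3$ is
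a Cantor set of Jordan curves if $\lambda\ne0$ is small. The wandering
curves in this example are \emph{buried}: they are disjoint from the
boundaries of all Fatou domains. A Julia component that is not buried is
said to be \emph{exposed}. All Julia components of a polynomial are
exposed, so the Branner--Hubbard problem for rational maps takes the
following form.

\begin{prob}\label{pr:main}
Is every wandering exposed Julia component of a rational map a point?
\end{prob}

The proofs of Theorem~\ref{t:poly} give an affirmative answer for maps
with a completely invariant attracting basin. As far as we know, all
other earlier results restrict the recurrence of critical points.
Pilgrim and Tan \cite{PT00} described the wandering components of
geometrically finite maps. The closest result is due to Gao, Xu and Yang
\cite{GXY}, who obtained an affirmative answer when no wandering Julia
component containing a critical point is recurrent. (We quote this
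result from memory, and do not use it.)

Cui and Peng \cite{CP08} showed that the dynamics on an infinitely
connected attracting basin is conformally conjugate to the dynamics on a
completely invariant basin of another rational map; see \cite{GGP25} for
parabolic basins. This does not settle Problem~\ref{pr:main}, because a
conformal map of an infinitely connected domain can turn a point of the
boundary into a continuum.

The difficulty is that a complementary component of a basin $U$ may
contain other preimages of $U$. It is then mapped onto the whole sphere,
and the puzzle pieces around it are not mapped properly to puzzle
pieces. For the parabolic case of Theorem A below, we adapt the proof of
the following theorem of Blokh,
Oversteegen, Ptacek and Timorin.

\begin{thm}[Theorem B of \cite{BOPT}]\label{t:bopt}
Let $f$ be a polynomial, and let $Y$ be a full continuum with
$f(Y)\subset Y$. Then $Y$ is the filled Julia set of a polynomial-like
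restriction of $f$ if and only if it is a component of $f^{-1}(f(Y))$
and contains the immediate basins of its attracting and parabolic
points.
\end{thm}

The idea of its proof is to look at $Y$ only from the outside. A
continuum that is isolated in its preimage has an \emph{external map} in
the sense of Douady and Hubbard \cite{DH85}. This is an analytic circle
covering obtained by uniformization and reflection, and its non-repelling
points are excluded by pulling their basins back to the dynamical plane.
Similarly, the complementary components of a basin are
isolated in their preimages \emph{from the outside}, whatever $f$ does in
their interiors. The resulting external dynamics replaces the missing
polynomial-like structure, and leads to an affirmative answer to
Problem~\ref{pr:main} for all rational maps.

\section{Main results}\label{s:main}

Our arguments only use the map near the closure of a basin, so we work
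in this generality.

\begin{dfn}\label{d:basin}
A domain $U\subset\Ch$ is a \emph{basin} of $f$ if $f$ is holomorphic in
a neighborhood of $\ol U$, maps $U$ properly onto itself, and has a fixed
point $p$ of one of the following two kinds:
\begin{enumerate}
\item $p\in U$ is attracting, and all orbits in $U$ converge to $p$;
\item $p\in\partial U$ is parabolic with multiplier $1$, and all orbits
in $U$ enter an attracting petal of $p$ contained in $U$.
\end{enumerate}
Components of $\Ch\sm U$ are called \emph{holes}.
\end{dfn}

Holes are full continua or points, and their boundaries are the
components of $\partial U$. For every hole $K$, there is a hole $f_*K$
such that $f(\partial K)=\partial f_*K$. We call $K$ periodic or
wandering according to its orbit under $f_*$. In
Section~\ref{s:holes}, we define the \emph{external degree} $\deg K$,
which is the degree of $f$ on suitable curves in $U$ that closely
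surround $K$. The main result of that section is Theorem A.

\begin{thmA}
A periodic hole is a point if and only if all holes in its cycle have
external degree one. There are only finitely many non-degenerate
periodic holes.
\end{thmA}

To study wandering holes, we extend $f$ to a branched covering of the
sphere, of some degree $d$, and exhaust $U$ by finitely connected
domains. Their complementary components are called \emph{pieces}, and
$f_*$ acts on pieces too. A \emph{chain} is a sequence of pieces
$T_0,\dots,T_s$ with $f_*T_j=T_{j+1}$. Its \emph{order} is the number of
$j<s$ such that $T_j$ meets a certain finite set $E$; for a rational map,
$E$ is the set of critical points. For pieces $I\subset T$, let $W(I,T)$
be the reciprocal of the modulus of the annulus between them. In
Section~\ref{s:pull}, we show that these widths obey the same estimates
as for polynomials, even though $f(T_j)$ may be the whole sphere.

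\begin{thmB}
There are constants $c_\mu$, depending only on $f$, $U$ and $\mu$, with
the following property. Let $I_j\subset C_j\subset T_j$, where
$0\le j\le s$, be three chains with $I_s\subset\inte C_s$. If $(T_j)$
has order at most $\mu$ and $(C_j)$ has order at most $\nu$, then
\begin{enumerate}
\item $W(I_0,T_0)\le 2d^\mu\, W(I_s,T_s)+c_\mu$;
\item $W(I_0,T_0)\le 4d^\nu\sqrt{W(I_s,T_s)\,W(I_s,C_s)}+c_\mu$.
\end{enumerate}
\end{thmB}

Theorem B rests on the Quasi-Additivity Law of Kahn and Lyubich
\cite{KL09a}. In Section~\ref{s:proof}, we use it to prove our principal
result.

\begin{thmC}
Every wandering hole of a basin is a point. Thus, a hole is
non-degenerate if and only if it is eventually mapped to a periodic hole
of external degree at least two.
\end{thmC}

\begin{cor}\label{c:rat}
Let $f$ be a rational map of degree at least two.
\begin{enumerate}
\item Every wandering exposed Julia component is a point.
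\item Every Fatou domain has at most countably many non-degenerate
boundary components.
\item The set $J(f)$ is a Cantor set if and only if all periodic Julia
components are points.
\end{enumerate}
\end{cor}

\begin{cor}\label{c:mero}
Let $U$ belong to a cycle of bounded attracting or parabolic Fatou
domains of a transcendental meromorphic function. Then every component
of $\partial U$ is either a point or eventually periodic.
\end{cor}

In the proof of Theorem C, a gain from many nested annuli is played
against a loss under a long pullback. This scheme is due to Kahn and
Lyubich \cite{KL09b}, who used it for unicritical polynomials. The proofs
of Theorem~\ref{t:poly} deal with several critical points by means of the
enhanced nest of \cite{KSS07}. We use a simpler nest, which need not be
centered at a critical point, and we do not rely on
Theorem~\ref{t:poly}. We prove nothing about buried components; in
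particular, we do not know whether a wandering Julia component and all
its images can have three or more complementary components.

\medskip

{\footnotesize \emph{Notation and Preliminaries:} $\Ch$ is the Riemann
sphere, $\disk$ is the open unit disk, and $f^n$ is the $n$-th iterate of
$f$. A continuum is \emph{full} if its complement in $\Ch$ is connected;
the boundary of a full continuum is connected. By a \emph{petal} we mean
a Jordan domain that a Fatou coordinate maps onto a right half-plane. We
use standard facts about Fatou domains, local coordinates at fixed
points, and moduli of annuli, as presented in \cite{Mil06}.}

\section{Holes of a basin}\label{s:holes}

From now on, $U$ is a basin of $f$, and $p$ is the fixed point from
Definition~\ref{d:basin}. Note that $f(\partial U)\subset\partial U$,
and that $f^n\to p$ uniformly on compact subsets of $U$.

\subsection{Marked points and pieces}
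The first lemma is not needed if $f$ is rational.

\begin{lem}\label{l:ext}
There is a smooth branched covering $\Ch\to\Ch$ that coincides with $f$
near $\ol U$.
\end{lem}

\begin{proof}
If $\ol U=\Ch$, then $f$ is rational. Otherwise we may assume that
$\ol U\subset\C$. Choose a compact connected neighborhood $L$ of $\ol U$,
near which $f$ is holomorphic and finite. Let $q$ be a polynomial with
the same zeros as $f'$ in $L$, counting multiplicities. Write
$f=r+q^2f_1$, where $r$ is a polynomial and $f_1$ is holomorphic near
$L$. Approximating $f_1$ by Runge's theorem, we obtain a rational map
$R=f+(f')^2\varepsilon$, where $\varepsilon$ is holomorphic and as small
on $L$ as we wish.

The function
$$
\Psi(z,w)=\frac{f(z+f'(z)w)-f(z)}{f'(z)^2}=w+O(w^2)
$$
is holomorphic near $L\times\{0\}$. Hence $\Psi(z,w)=\varepsilon(z)$ has
a small holomorphic solution $w(z)$ in $\inte L$. The map
$\tau(z)=z+f'(z)w(z)$ is close to the identity and satisfies
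$f\circ\tau=R$. Multiplying $\tau-\mathrm{id}$ by a fixed cutoff function
equal to $1$ near $\ol U$, we extend $\tau$ to a diffeomorphism of $\Ch$.
Then $R\circ\tau^{-1}$ is the desired covering.
\end{proof}

We denote this covering by $f$ again, and let $d$ be its degree. Fix a
smooth function $\chi:\Ch\to[0,1]$ such that $\chi=1$ near $\ol U$, and
$f$ is holomorphic near $\supp\chi$. If $f$ is rational, take
$\chi\equiv1$. The closure of $\{\chi\ne1\}$ is disjoint from $\ol U$,
so it meets only finitely many holes. Let $E$ consist of the critical
points of $f$ together with one point from each of these holes. Put
$\beta=\#E$. A set is \emph{marked} if it meets $E$.

Let $\Pi\subset U$ be a small disk around $p$ with
$f(\ol\Pi)\subset\Pi$, or a petal with $f(\ol\Pi\sm\{p\})\subset\Pi$. Let
$\Pi_n$ be the component of $f^{-n}(\Pi)$ containing $\Pi$. The domains
$\Pi_n$ are finitely connected, increase, and exhaust $U$. Fix $N$ such
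that $\Pi_{N+1}$ contains all preimages in $U$ of some point of $\Pi$,
and set $D_m=\Pi_{N+m}$. Every component of $f^{-1}(D_m)\cap U$ contains
one of these preimages. Therefore,
\begin{equation}\label{e:pre}
f^{-1}(D_m)\cap U=D_{m+1}\qquad(m\ge0).
\end{equation}
The choice of $\Pi$ also implies that
\begin{equation}\label{e:touch}
z\in\ol{D}_m\sm D_{m+1}\quad\Longrightarrow\quad
f^{m+N}(z)=p\in\partial U .
\end{equation}

A \emph{piece of depth $m$} is a component of $\Ch\sm D_m$. We write
$|Y|$ for the depth of a piece $Y$. Pieces are non-degenerate full
continua, there are finitely many of each depth, and any two pieces are
nested or disjoint. Every hole is the intersection of the pieces
containing it. The set $\Hc$ of holes is a compact space, in which pieces
define a basis of open and closed sets. Note that $\chi=1$ on every
unmarked piece.

\subsection{External degrees}
Let $Z$ be a piece of depth $m$, and let $\psi:\Ch\sm Z\to\disk$ be a
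Riemann map. A \emph{collar} of $Z$ is an annulus
$A=\{r<|\psi|<1\}$, where $r$ is so close to $1$ that $\ol A\sm Z$ lies in
$D_m$ and contains no critical values of $f$.

The map $f:D_{m+1}\to D_m$ is a proper map of finitely connected
domains. Hence the preimage in $D_{m+1}$ of disjoint collars of all
pieces of depth $m$ consists of annuli, one adjacent to each piece of
depth $m+1$. Suppose that the annulus $A'$ adjacent to $Y$ covers the
collar $A$ of $Z$. Then we write $f_*Y=Z$, and call the degree of
$f:A'\to A$ the \emph{external degree} $\deg Y$.

Consider the Jordan disks $\Delta'=Y\cup A'$ and $\Delta=Z\cup A$. The
set $\Delta'\cap U$ is connected, since $U$ is connected and contains
$\partial\Delta'$. By \eqref{e:pre}, it contains no preimages of
$\partial\Delta$, and the preimages of $A$ in it form $A'$. It follows
that
\begin{equation}\label{e:proper}
f:\Delta'\cap U\to\Delta\cap U\quad
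\text{is proper of degree }\deg Y .
\end{equation}
The same construction applies to iterates of $f$, and external degrees
multiply.

\begin{lem}\label{l:pieces}
Let $Y$ be a piece of positive depth, and set $Z=f_*Y$.
\begin{enumerate}
\item We have $f(\partial Y)\subset\partial Z$.
\item If $Y'\subset Y$ is a piece, then $f_*Y'\subset Z$. For every piece
$Z'\subset Z$, the external degrees of the pieces $Y'\subset Y$ with
$f_*Y'=Z'$ add up to $\deg Y$.
\item If $Y$ is unmarked, then $f$ maps $Y$ homeomorphically onto $Z$,
and $\deg Y=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (1) holds because $f:A'\to A$ is a covering. Claim (2) follows from
\eqref{e:proper} by counting preimages of a point in a thin collar of
$Z'$.

To prove (3), let $\Sigma$ be the component of $f^{-1}(\Delta)$
containing $A'$. Since $f(\partial\Delta')=\partial\Delta$, we have
$\Sigma\subset\Delta'$. There are no critical points in $\ol{\Delta'}$,
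so $f:\ol\Sigma\to\ol\Delta$ is an unbranched covering of a closed disk,
i.e., a homeomorphism. Thus $\partial\Sigma$ is a Jordan curve containing
$\partial\Delta'$, and $\Sigma=\Delta'$.
\end{proof}

By Lemma~\ref{l:pieces}(2), the map $f_*$ induces a continuous self-map
of $\Hc$. Moreover, the external degrees of the pieces containing a hole
$K$ do not increase with depth. Their eventual value is denoted by
$\deg K$. Applying \eqref{e:proper} to pieces shrinking to $K$, we obtain
$f(\partial K)=\partial f_*K$. In particular, $K$ is a point if and only
if $f_*K$ is a point.

Given a hole $K$, we write $K_j=f_*^jK$. For $0\le i\le e$, we let
$$
Y(i,e)=\text{the piece of depth $e-i$ that contains $K_i$}.
$$
Thus, $f_*Y(i,e)=Y(i+1,e)$ for $i<e$, and $Y(i,e+1)\subset Y(i,e)$.

\begin{lem}\label{l:annuli}
Let $P$ be a piece with $p\notin P$. Suppose that there is a constant $D$
such that, for infinitely many $j$, we have $K_j\subset P$ and
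$$
\prod_{0\le i<j}\deg Y(i,j+|P|)\le D .
$$
Then $K$ is a point.
\end{lem}

\begin{proof}
The orbits of the critical points lying in $U$ accumulate only at $p$.
Hence $P$ has a collar $A$ disjoint from these orbits, with
$p\notin\ol A$. For each $j$ as in the statement, $A$ lifts under $f^j$
to an annulus $A_j\subset U$ adjacent to $Y(0,j+|P|)$, and the degree of
$f^j:A_j\to A$ is at most $D$. Fix an essential annulus $A^*\Subset A$,
and let $A_j^*$ be its preimage in $A_j$. The annuli $A_j^*$ are
compactly contained in $U$, and their moduli are bounded from below.

By \eqref{e:proper}, the part of $U$ in the disk $Y(0,j+|P|)\cup A_j$ is
mapped by $f^j$ into $P\cup A$. Since $f^j\to p$, these disks eventually
miss any given compact subset of $U$. Therefore, infinitely many of the
annuli $A_j^*$ are disjoint and separate $K$ from a fixed disk in $U$. By
the Gr\"otzsch inequality, $K$ is a point.
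\end{proof}

\subsection{Periodic holes}
We can now describe the periodic holes. The last part of the proof adapts
the proof of Theorem~\ref{t:bopt}.

\begin{thmA}
A periodic hole is a point if and only if all holes in its cycle have
external degree one. There are only finitely many non-degenerate
periodic holes.
\end{thmA}

\begin{proof}
Let $K$ have period $q$. If $K$ is a point, then the product of the
external degrees along its cycle is the local degree of $f^q$ at this
point. Were it greater than one, the point would be superattracting and
would attract nearby points of $U$. It would then coincide with $p$,
which is impossible by Definition~\ref{d:basin}.

Conversely, suppose that all external degrees in the cycle equal one. If
$p\notin K$, apply Lemma~\ref{l:annuli} to a sufficiently deep piece
containing $K$. It remains to consider the case $p\in K$, in which $p$ is
parabolic and $f_*K=K$. Assume that $K$ is not a point.

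Take a piece $Y\supset K$ with $\deg Y=1$ and $Y\cap E\subset K$, and let
$\Delta'$ and $\Delta$ be as in \eqref{e:proper}. Every hole $K'\ne K$ in
$Y$ is unmarked. By Lemma~\ref{l:pieces}, we have $f(K')=f_*K'\ne K$.
Hence $f$ maps $\Delta'\sm K$ holomorphically into $\Delta\sm K$. Let
$\psi:\Ch\sm K\to\disk$ be a Riemann map. The map
$F=\psi\circ f\circ\psi^{-1}$ is defined near the unit circle, and
$|F(w)|\to1$ as $|w|\to1$. By reflection, $F$ extends analytically across
the circle. It has no critical points on the circle since it preserves
the inner side, and its degree there is $\deg Y=1$. So $F$ restricts to
an analytic circle diffeomorphism, which is not the identity.

Let $z\in U$, and set $w_n=\psi(f^n(z))$. The Fatou coordinate on $\Pi$
shows that the hyperbolic distance in $\disk$ between $w_n$ and $w_{n+1}$
tends to $0$. Since also $|w_n|\to1$, the map $F$ has a fixed point on
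the circle. Take an arc of the circle between consecutive fixed points.
Orbits in this arc converge to one of its endpoints $\zeta$. In a Koenigs
or Fatou coordinate at $\zeta$ that is real on the arc, $F$ is a real
contraction or a real translation. Hence, by the Koebe distortion
theorem, there is a half-disk $H\subset\disk$ centered on the arc such
that, for each $w\in H$, the ratio
$$
|F^{n+1}(w)-F^n(w)|\,\big/\,(1-|F^n(w)|)
$$
is bounded away from $0$. By what we have just seen, $\psi^{-1}(H)$ is
disjoint from $U$. Being connected, it lies in a hole other than $K$.
However, it accumulates on $K$, a contradiction.

Finally, every hole of external degree at least two is marked, by
Lemma~\ref{l:pieces}(3). There are only finitely many marked holes.
\end{proof}

\section{Pullbacks of pieces}\label{s:pull}

For a compact subset $X$ of a Riemann surface $V$, let $\cp(X,V)$ be the
infimum of the Dirichlet integrals of compactly supported Lipschitz
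functions $V\to[0,1]$ that equal $1$ on $X$. This \emph{capacity} equals
the extremal width of the family of curves connecting $X$ to the boundary
of $V$. It is monotone, subadditive in $X$, and continuous under monotone
approximation of $X$ from outside and of $V$ from inside. Passing to full
preimages under a holomorphic branched covering multiplies it by the
degree. For pieces $I\subset T$, set
$$
W(I,T)=\cp(I,\inte T)
$$
if $I\subset\inte T$, and $W(I,T)=\infty$ otherwise. We need the
following form of the Gr\"otzsch inequality.

\begin{lem}\label{l:series}
Let $T_1\supset I_1\supset T_2\supset\dots\supset T_M\supset I_M$ be
pieces with $W(I_i,T_i)\le w$ for all $i$. Then $W(I_M,T_1)\le w/M$.
\end{lem}

\begin{proof}
Average test functions for the $M$ pairs. Almost everywhere, at most one
of their gradients is nonzero.
\end{proof}

Let $S$ be a compact Riemann surface with boundary. An \emph{archipelago}
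is an open set $A\Subset\inte S$, whose closure is a smoothly bounded
surface of finite type, not necessarily connected. For archipelagos
$A_1,\dots,A_n$ with disjoint closures, set
\begin{gather*}
\Xc=\cp\Big(\bigcup_j\ol A_j,\inte S\Big),\qquad
\Yc=\sum_j\cp(\ol A_j,\inte S),\\
\Zc=\sum_j\cp\Big(\ol A_j,\ \inte S\sm\bigcup_{i\ne j}\ol A_i\Big).
\end{gather*}
The \emph{topological complexity} of this configuration is the total
number of boundary curves of the $A_j$ minus the Euler characteristic of
$S$.

\begin{thm}[Quasi-Additivity Law \cite{KL09a}]\label{t:qa}
There is a constant $c$, depending only on the topological complexity,
such that $\Yc\ge c$ implies $\Yc^2\le2\Xc\Zc$.
\end{thm}

Pullbacks of our pieces are not simply connected, so we need the Covering
Lemma of \cite{KL09a} for multiply connected surfaces. We include its
derivation from Theorem~\ref{t:qa}; the use of a Galois covering is due
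to Kahn and Lyubich.

\begin{lem}\label{l:cover}
Let $B\Subset B'\Subset V$ be Jordan disks with analytic boundaries. Let
$g:\ol\Sigma\to\ol V$ be a holomorphic branched covering of degree at
most $D$ by a connected planar bordered surface, with no critical values
on the boundaries of the three disks. Let $\Lambda'$ be a component of
$g^{-1}(B')$, on which $g$ has degree at most $\delta$, and set
$\Lambda=\Lambda'\cap g^{-1}(\ol B)$. Then
$$
\cp(\Lambda,\Sigma)\le
\delta\sqrt{2\,\cp(\ol B,V)\,\cp(\ol B,B')}+c(D).
$$
\end{lem}

\begin{proof}
We may assume that the two degrees are exactly $D$ and $\delta$. The
surface $\Sigma$ is planar and has at most $D$ boundary curves. By the
Riemann--Hurwitz formula, $g$ has at most $2D-2$ critical points. Let
$S\to\ol V$ be the Galois covering corresponding to the kernel of the
monodromy of $g$. It factors through $\ol\Sigma$, and its degree $k$ is
at most $D!$.

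Let $A_1',\dots,A_n'$ be the components of the preimage of $B'$ in $S$,
and let $A_j$ be the preimage of $B$ in $A_j'$. The topological
complexity of the archipelagos $A_j$ is bounded in terms of $D$. The deck
group permutes them transitively, so $w=\cp(\ol A_j,\inte S)$ does not
depend on $j$, and each $A_j'$ covers $B'$ with degree $k/n$. We have
$$
\Xc=k\cp(\ol B,V),\qquad \Yc=nw,\qquad
\Zc\le\sum_j\cp(\ol A_j,A_j')=k\cp(\ol B,B').
$$

The covering $S\to\ol\Sigma$ has degree $k/D$. Comparing degrees over
$B'$, we see that the preimage of $\Lambda'$ consists of $n\delta/D$ of
the sets $A_j'$. By subadditivity,
$$
\frac kD\,\cp(\Lambda,\Sigma)\le\frac{n\delta}{D}\,w,
\qquad\text{i.e.,}\qquad
\cp(\Lambda,\Sigma)\le\frac{\delta}{k}\,\Yc .
$$
It remains to use the inequality $\Yc\le\sqrt{2\Xc\Zc}+c$ given by
Theorem~\ref{t:qa}.
\end{proof}

Recall that the order of a chain $T_0,\dots,T_s$ is the number of marked
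pieces among $T_0,\dots,T_{s-1}$.

\begin{thmB}
There are constants $c_\mu$, depending only on $f$, $U$ and $\mu$, with
the following property. Let $I_j\subset C_j\subset T_j$, where
$0\le j\le s$, be three chains with $I_s\subset\inte C_s$. If $(T_j)$
has order at most $\mu$ and $(C_j)$ has order at most $\nu$, then
\begin{enumerate}
\item $W(I_0,T_0)\le 2d^\mu\, W(I_s,T_s)+c_\mu$;
\item $W(I_0,T_0)\le 4d^\nu\sqrt{W(I_s,T_s)\,W(I_s,C_s)}+c_\mu$.
\end{enumerate}
\end{thmB}

\begin{proof}
Interior components of a full continuum are simply connected. Hence we
can choose Jordan disks $B\Subset B'\Subset V$ with
$$
I_s\subset B,\qquad B'\Subset\inte C_s,\qquad V\Subset\inte T_s,
$$
such that $\cp(\ol B,V)$ and $\cp(\ol B,B')$ are as close as we wish to
$W(I_s,T_s)$ and $W(I_s,C_s)$. We take their boundaries to be analytic
and free of critical values of $f^s$.

We pull back the boundary of $I_s$ rather than $I_s$ itself. By
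Lemma~\ref{l:pieces}(1), the connected set $\partial I_0$ is mapped by
$f^s$ into $B$. Let $\Sigma$ and $\Lambda'$ be the components of
$f^{-s}(V)$ and $f^{-s}(B')$ that contain $\partial I_0$. The connected
set $f^j(\Sigma)$ meets $T_j$. It is disjoint from $\partial T_j$, since
$f^{s-j}(\partial T_j)\subset\partial T_s$. Therefore,
$$
f^j(\Sigma)\subset\inte T_j\qquad\text{and, similarly,}\qquad
f^j(\Lambda')\subset\inte C_j .
$$
By Lemma~\ref{l:pieces}(3), the map $f$ is injective on unmarked pieces.
So $f^s$ has degree at most $d^\mu$ on $\Sigma$, and at most $d^\nu$ on
$\Lambda'$.

Equip $\Sigma$ with the complex structure pulled back from $V$ by $f^s$,
and set $\Lambda=\Lambda'\cap f^{-s}(\ol B)$. Then
$\cp(\Lambda,\Sigma)\le d^\mu\cp(\ol B,V)$, and Lemma~\ref{l:cover}
applies with $D=d^\mu$ and $\delta=d^\nu$. Both claims will follow once
we show that
\begin{equation}\label{e:cut}
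W(I_0,T_0)\le2\cp(\Lambda,\Sigma)+2\mu^2d^\mu\|\nabla\chi\|_2^2 .
\end{equation}

Let $G$ be a test function for $(\Lambda,\Sigma)$, and set
$\rho=\prod_{j<s}\chi\circ f^j$. Near $\supp\rho$, the iterates
$f,\dots,f^s$ are holomorphic, so the complex structure of $\Sigma$ is
the standard one there. We have $\rho G=1$ near $\partial I_0$, because
$\partial I_0\subset\ol U$. Define $u=1$ on $I_0$, $u=\rho G$ on
$\Sigma\sm I_0$, and $u=0$ elsewhere. Then $u$ is a test function for
$(I_0,\inte T_0)$. If $T_j$ is unmarked, then $\chi\circ f^j=1$ on
$\Sigma$. For each of the remaining, at most $\mu$, values of $j$, the
map $f^j$ is at most $d^\mu$-to-one on $\Sigma$. Hence
$$
\|\nabla u\|_2\le\|\nabla G\|_2+\mu\, d^{\mu/2}\|\nabla\chi\|_2,
$$
which implies \eqref{e:cut}.
\end{proof}

\section{Proof of Theorem C}\label{s:proof}

Fix a wandering hole $K$, and let $\omega\subset\Hc$ be the set of limit
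points of its orbit $(K_j)$. We keep the notation $Y(i,e)$ from
Section~\ref{s:holes}.

\subsection{Visits and returns}
A \emph{visit} to a piece $P$ is a time $j\ge0$ with $K_j\subset P$. The
piece is \emph{recurrent} if it has infinitely many visits. If $j<j'$ are
consecutive visits, then $j'-j$ is a \emph{return time}, and the piece
$Y(j,j'+|P|)\subset P$ is the \emph{return domain at $j$}.

Let $R$ be a return domain. Then every visit to $R$ is a visit to $P$
with return time $|R|-|P|$, and $R$ is the return domain at that visit.
Indeed, whether $K_{j+i}$ lies in $P$, for $0\le i\le|R|-|P|$, is
determined by $f_*^iR$. In particular, distinct return domains of $P$ are
disjoint.

\begin{lem}\label{l:order}
Suppose that $Y(b,e)=P$, and that there are at most $n$ visits to $P$ in
the time interval $[a,b]$. Then every point belongs to at most $n$ of the
pieces $Y(i,e)$ with $a\le i\le b$. Hence this chain has order at most
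$\beta n$.
\end{lem}

\begin{proof}
If the pieces with indices $i_1<\dots<i_l$ have a common point, then they
are all contained in $Y(i_l,e)$. Applying $f_*^{b-i_l}$, we see that the
$l$ times $i_r+b-i_l\in[a,b]$ are visits to $P$.
\end{proof}

The next lemma is where we use that $K$ is wandering.

\begin{lem}\label{l:vary}
There is $m_0$ such that, for every recurrent piece $P$ with
$|P|\ge m_0$, the sequence of return domains at successive visits is not
eventually constant.
\end{lem}

\begin{proof}
A piece of external degree greater than one is marked. If it is deep, it
contains one of the finitely many marked holes. So we can choose
$m_0\ge1$ such that every recurrent piece $Y$ with $|Y|\ge m_0$ and
$\deg Y>1$ contains a hole $H\in\omega$ with $\deg H=\deg Y$.

Suppose that all visits to $P$ from time $j$ on have the same return
domain $R$, with return time $q$. For $1\le t\le q$, set $R_t=f_*^tR$,
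and let $\Omega_t\subset\Hc$ be the closure of $\{K_{j+t+iq}:i\ge0\}$.
All holes of $\Omega_t$ lie in $R_t$, and
$f_*\Omega_t\subset\Omega_{t+1}$, where $\Omega_{q+1}$ means $\Omega_1$.
The pieces $R_t$ are disjoint by Lemma~\ref{l:order}. Hence every hole of
$\omega$ that lies in $R_t$ belongs to $\Omega_t$.

We claim that each $\Omega_t$ lies in a single piece of every depth $m$.
This is true for $m\le|R_t|$. Suppose that the claim holds, for all $t$,
at some depth $m$, and fix $t$ with $m\ge|R_t|$. Let $Z$ be the piece of
depth $m$ containing $\Omega_{t+1}$. Then $\Omega_t$ is covered by the
pieces $Y\subset R_t$ with $f_*Y=Z$. By Lemma~\ref{l:pieces}(2), their
external degrees add up to $\deg R_t$. If $\deg R_t=1$, there is only one
such piece. Otherwise, $R_t$ contains a hole $H\in\Omega_t$ with
$\deg H=\deg R_t$. The piece $Y$ containing $H$ then accounts for the
whole sum, and again there is only one piece. This proves the claim.

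Thus, each $\Omega_t$ is a single hole, and $K$ is eventually periodic, a
contradiction.
\end{proof}

\begin{lem}\label{l:unbounded}
If $K$ is not a point, then there is $m_1$ with the following property.
No visited piece of depth at least $m_1$ contains $p$, and every
recurrent piece of depth at least $m_1$ has bounded return times.
\end{lem}

\begin{proof}
Suppose that a recurrent piece $P$ with $p\notin P$ has unbounded return
times. Let $R$ be a return domain of $P$, let $j$ be the first visit to
$R$, and set $j'=j+|R|-|P|$. Apply Lemma~\ref{l:order} to $R$ on $[0,j]$
and to $P$ on $[j,j']$. It shows that the chain $Y(i,j'+|P|)$, where
$0\le i\le j'$, has order at most $3\beta$. So the product of its
external degrees is at most $d^{3\beta}$. Since $j'$ can be arbitrarily
large, $K$ is a point by Lemma~\ref{l:annuli}, a contradiction. Thus,
recurrent pieces that do not contain $p$ have bounded return times.

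If $p\in U$, we are done. Otherwise $p$ lies in a fixed hole $H$, and it
suffices to show that $H\notin\omega$, as $K_j\ne H$ for all $j$. We
cannot have $\omega=\{H\}$, since then the piece of depth $m_0$
containing $H$ would contradict Lemma~\ref{l:vary}. So there is a
recurrent piece $P$ with $p\notin P$. If $H\in\omega$, then the orbit of
$K$ stays close to the fixed hole $H$ for arbitrarily long times. Hence
$P$ has unbounded return times, which we have excluded.
\end{proof}

\subsection{A nest of double returns}
Until the end of the proof of Theorem C, assume that $K$ is not a point.
We construct recurrent pieces $P_0\supset P_1\supset\cdots$. Let $P_0$ be
any recurrent piece of depth at least $\max(m_0,m_1)$.

Suppose that $P_n$ is defined. By Lemma~\ref{l:vary}, there are
infinitely many triples of consecutive visits $j<j'<j''$ to $P_n$ such
that the return domains at $j$ and at $j'$ are different. By
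Lemma~\ref{l:unbounded}, there are only finitely many possibilities for
the piece $Y(j,j''+|P_n|)$. Let $P_{n+1}$ be one that occurs for
infinitely many triples, and set $\tau_n=|P_{n+1}|-|P_n|$.

\begin{lem}\label{l:nest}
The pieces $P_n$ have the following properties.
\begin{enumerate}
\item We have $f_*^{\tau_n}P_{n+1}=P_n$. If $a$ is a visit to $P_{n+1}$,
then $[a,a+\tau_n]$ contains exactly three visits to $P_n$, including
both endpoints.
\item All return times to $P_{n+1}$ are at least $\tau_n$, and
$\tau_{n+1}\ge2\tau_n$.
\item For all large $n$, the number
$$
\kappa_n=\max\{W(R,P_n):R\text{ is a return domain of }P_n\}
$$
is finite.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (1) holds by construction. Consider the middle one of the three
visits in (1). The return domain of $P_n$ at this visit is different
from, hence disjoint from, the one containing $P_{n+1}$. So it is not a
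visit to $P_{n+1}$, and return times to $P_{n+1}$ are at least $\tau_n$.
The number $\tau_{n+1}$ is a sum of two such return times. This proves
(2).

The piece $P_n$ has finitely many return domains. To prove (3), we need
to show that each of them, say $R$, lies in $\inte P_n$. Set $m=|P_n|$.
By (2), we have $|R|-m\ge m_1+N$ if $n$ is large. Suppose that
$z\in R\cap\partial P_n$. Then $z\in\ol D_m\sm D_{m+1}$, and
$z\in\partial R$. By \eqref{e:touch} and Lemma~\ref{l:pieces}(1), the
piece $f_*^{m+N}R$ contains $p$. This piece is visited and has depth at
least $m_1$, contrary to Lemma~\ref{l:unbounded}.
\end{proof}

Let $t$ be any time, let $j$ be the first visit to $P_n$ at or after $t$,
and let $j'$ be the next visit. By Lemma~\ref{l:order}, the chain from
$Y(t,j+|P_n|)$ to $P_n$ has order at most $\beta$. Theorem B(1), applied
with $C_i=T_i$, gives
\begin{equation}\label{e:land}
W\big(Y(t,j'+|P_n|),\,Y(t,j+|P_n|)\big)\le a_0(\kappa_n+1),
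\end{equation}
where the constant $a_0$ does not depend on $n$ and $t$.

\begin{prop}\label{p:bound}
We have $\limsup_{n\to\infty}\kappa_n<\infty$.
\end{prop}

\begin{proof}
Let $M$ be a positive integer to be chosen later. Take $n$ so large that
$\kappa_i$ is finite for all $i\ge n-M$, and set
$$
T=P_{n-M},\qquad P=P_n,\qquad Q=P_{n+2},\qquad
\kappa=\max_{n-M\le i\le n}\kappa_i .
$$
Let $a<a'$ be consecutive visits to $Q$. We will estimate the width of
the return domain at $a$. Set $e=a+|Q|$, $s=e-|P|$ and $t=e-|T|$. By
Lemma~\ref{l:nest}(1),
$$
Y(a,e)=Q,\qquad Y(s,e)=P,\qquad Y(t,e)=T .
$$

\emph{Step 1: many annuli in $T$.} For $n-M\le i\le n$, let $t_i$ be the
first visit to $P_i$ at or after $t$, and let $t_i'$ be the next one. Set
$$
L_i=Y(t,t_i+|P_i|),\qquad L_i'=Y(t,t_i'+|P_i|).
$$
Then $L_{n-M}=T$. For $i<n$, both $t_{i+1}$ and $t_{i+1}+\tau_i$ are
visits to $P_i$, and $t_{i+1}\ge t$. Hence $t_{i+1}+\tau_i\ge t_i'$,
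which means that $L_{i+1}\subset L_i'$. By \eqref{e:land} and
Lemma~\ref{l:series},
\begin{equation}\label{e:gain}
W(L_n',L_n)\le a_0(\kappa+1),\qquad
W(L_n',T)\le\frac{a_0(\kappa+1)}{M+1}.
\end{equation}

\emph{Step 2: orders of the pullbacks.} Let $s=s_0<s_1<s_2<\cdots$ be the
visits to $P$ from time $s$ on. By Lemma~\ref{l:nest}(2),
$$
t-s=\tau_{n-M}+\dots+\tau_{n-1}<2\tau_{n-1}\le s_2-s .
$$
Thus, $t_n\le s_2$ and $t_n'\le s_3$.

Now pull the pieces $L_n'\subset L_n\subset T$ back from time $t$ to time
$a$. The chain of $T$ consists of the pieces $Y(i,e)$ with
$a\le i\le t$. It is a concatenation of $M+2$ chains, each leading from
some $P_{r+1}$ to $P_r$. By Lemmas~\ref{l:order} and \ref{l:nest}(1), its
order is at most $\mu=3\beta(M+2)$.

The chain of $L_n$ consists of the pieces $Y(i,t_n+|P|)$ with
$a\le i\le t$. For $i<s$, these are contained in the pieces $Y(i,e)$ of
the chain leading from $Q$ to $P$, so at most $6\beta$ of them are
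marked. The interval $[s,t_n]$ contains at most three visits to $P$, so
at most $3\beta$ of the remaining pieces are marked. The order of this
chain is therefore at most $\nu=9\beta$, \emph{independently of $M$}. By
Theorem B(2) and \eqref{e:gain},
\begin{equation}\label{e:improve}
W\big(Y(a,t_n'+|P|),\,Q\big)\le
\frac{4d^{9\beta}a_0(\kappa+1)}{\sqrt{M+1}}+c_\mu .
\end{equation}

\emph{Step 3: the return domain at $a$.} The time $b=a'+\tau_{n+1}$ is a
visit to $P_{n+1}$. Since $a'-a\ge\tau_{n+1}>\tau_n$, we have
$$
b>a+\tau_n+\tau_{n+1}=s .
$$
The interval $[b,b+\tau_n]$ contains three visits to $P$. Hence
$b+\tau_n\ge s_3\ge t_n'$, and
$$
a'+|Q|=b+\tau_n+|P|\ge t_n'+|P| .
$$
So the return domain $Y(a,a'+|Q|)$ is contained in $Y(a,t_n'+|P|)$, and
its width in $Q$ is bounded by the right-hand side of \eqref{e:improve}.

Choose $M$ so that $4d^{9\beta}a_0/\sqrt{M+1}\le1/2$. As the visit $a$
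was arbitrary, we obtain
$$
\kappa_{n+2}\le\frac12\max_{n-M\le i\le n}\kappa_i+\frac12+c_\mu
$$
for all large $n$. Hence the sequence $\kappa_n$ is eventually bounded.
\end{proof}

We can now complete the proofs of the results stated in
Section~\ref{s:main}.

\begin{proof}[Proof of Theorem C]
Suppose that a wandering hole $K$ is not a point. Apply \eqref{e:land}
with $t=0$, and use Proposition~\ref{p:bound}. We obtain pairs of pieces
$K\subset I\subset T$, with $|T|$ arbitrarily large and $W(I,T)$ bounded.
Choose a sequence of such pairs $(I_i,T_i)$ with $T_{i+1}\subset I_i$. By
Lemma~\ref{l:series}, we have $\cp(K,\inte T_1)=0$. This is impossible,
since a non-degenerate continuum has positive capacity. So every
wandering hole is a point.

A hole is a point if and only if its image under $f_*$ is a point.
Therefore, the second claim of the theorem follows from the first one and
Theorem A.
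\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rat}]
By Sullivan's theorem, every Fatou domain is mapped properly, by an
iterate of $f$, onto a periodic Fatou domain. The latter is either a
Siegel disk, a Herman ring, or a basin of an iterate of $f$. A Siegel
disk or a Herman ring has at most two boundary components, and they are
non-degenerate and periodic.

(1) Let $X$ be a wandering exposed Julia component. It suffices to show
that some image of $X$ is a point. Replacing $X$ by an image and $f$ by
an iterate, we may assume that $X$ meets the boundary of an invariant
Fatou domain $U$. Since $X$ wanders, $U$ is a basin. The component $X$
lies in a hole $K$ and meets the connected set $\partial K\subset J(f)$.
Hence $\partial K\subset X\subset K$. If $K$ were eventually periodic,
then so would be $X$. So $K$ is wandering, and it is a point by Theorem
C.

(2) For a basin, this follows from Theorems A and C, because $f_*$ is
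finite-to-one. For a Siegel disk or a Herman ring, it is clear. A proper
iterate between two Fatou domains is finite-to-one on boundary components
and preserves non-degeneracy, which gives the general case.

(3) Suppose that all periodic Julia components are points. Then
$J(f)\ne\Ch$, and there are no Siegel disks or Herman rings. Hence some
iterate of $f$ has a basin $U$ that is a Fatou domain. The boundary of a
periodic hole of $U$ lies in a periodic Julia component, so all periodic
holes are points. By Theorem C, all holes are points. Thus, the perfect
set $J(f)\subset\Ch\sm U$ is totally disconnected. The converse is
obvious.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:mero}]
The domains of the cycle are bounded, so their closures contain no poles.
Hence the first return map to $U$ is holomorphic near $\ol U$. It maps
$\partial U$ into the Julia set, and so it maps $U$ properly onto itself.
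Thus, $U$ is a basin of this map, and Theorem C applies.
\end{proof}

\end{document}
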